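\documentclass[a4paper,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label=(\alph*),font=\normalfont}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\OF}{\mathcal{O}_F}
\newcommand{\cN}{\mathcal{N}}

\title{Sums of squares in odd discriminant and the lifting problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{universal quadratic form, totally real field, sum of squares, lifting problem, Kitaoka's Conjecture}
\subjclass[2020]{11E12, 11E25, 11H55, 11R04, 11R80}

\begin{document}

\begin{abstract}
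We prove that $\Q$, $\Q(\sqrt5)$ and the cubic field of discriminant $49$ are the only totally real number fields that admit a universal quadratic form with rational integer coefficients. This solves the lifting problem in all degrees. Consequently, they are also the only totally real fields of odd discriminant in which twice every totally positive integer is a sum of squares. Kitaoka's Conjecture for odd discriminants is a special case.
\end{abstract}

\maketitle

\section{Introduction}

In 1945, Siegel \cite{Si} determined the totally real number fields in which every totally positive integer is a sum of integral squares. There are two: $\Q$, by Lagrange's theorem, and $\Q(\sqrt5)$, by a theorem of Maass \cite{Ma}. We show that exactly one more field appears when sums of squares are replaced by arbitrary positive definite forms over $\Z$.

Let $K$ be a totally real number field, $\OK$ its ring of integers, and $\OK^+$ the set of totally positive integers. A totally positive definite quadratic form over $\OK$ is \emph{universal} if it represents every element of $\OK^+$, and \emph{classical} if its cross coefficients lie in $2\OK$. A \emph{$\Z$-form} is a positive definite quadratic form with coefficients in $\Z$; it need not be classical.

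Kitaoka conjectured that a universal ternary classical form exists over only finitely many $K$. Chan--Kim--Raghavan \cite{CKR} found all the quadratic fields with such a form. Kala--Kramer--Kr\'asensk\'y \cite[Thm.~1.1]{KKK} proved that $\Q(\sqrt5)$ is the only example of odd discriminant, and Kala--Kominers--Oller--Yatsyna \cite{KKOY} recently completed the list with $\Q(\sqrt2)$ and $\Q(\sqrt3)$.

The argument of \cite{KKK} shows that if $\sqrt2\notin K$, then a universal ternary classical form makes every element of $2\OK^+$ a sum of four squares. This property alone was not known to restrict the degree of $K$. Instead, \cite{KKK} uses the special shape $x^2+y^2+2z^2+2w^2$ of the representation to reduce to Siegel's theorem. Our first result needs neither the shape nor a bound on the number of squares. Put $\rho=2\cos(2\pi/7)$.

\begin{theorem}\label{Th:squares}
For a totally real number field $K$ of odd discriminant, the following are equivalent:
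\begin{enumerate}
\item Every element of $2\OK^+$ is a sum of four squares in $\OK$.
\item Every element of $2\OK^+$ is a sum of squares in $\OK$.
\item Every element of $2\OK^+$ is represented over $\OK$ by some classical $\Z$-form.
\item $K$ is $\Q$, $\Q(\sqrt5)$ or $\Q(\rho)$.
\end{enumerate}
\end{theorem}

This extends the main theorem of \cite{KKK} to forms of arbitrary rank.

\begin{corollary}\label{Cor:rank}
Let $K$ be a totally real number field of odd discriminant. Suppose that $K$ admits a universal classical form $Q(x_1,\dots,x_n)$ such that $Q(x_1,\dots,x_{n-1},0)$ is a $\Z$-form of determinant $1$ or $2$. Then $K$ is $\Q$, $\Q(\sqrt5)$ or $\Q(\rho)$. For $n=3$, every universal classical form has this shape in a suitable basis, and $K=\Q(\sqrt5)$.
\end{corollary}

Both statements follow from our main result, which has no hypothesis on the discriminant, the degree or the rank.

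\begin{theorem}\label{Th:lifting}
For a totally real number field $K$, the following are equivalent:
\begin{enumerate}
\item Some $\Z$-form is universal over $K$.
\item Every element of $\OK^+$ is represented over $\OK$ by some $\Z$-form.
\item $K$ is $\Q$, $\Q(\sqrt5)$ or $\Q(\rho)$.
\end{enumerate}
\end{theorem}

Determining the fields with a universal $\Z$-form is the \emph{lifting problem} of Kala--Yatsyna \cite{KY1}, who solved it for quadratic fields and suggested this answer. Kim--Lee \cite{KL} settled cubic and biquadratic fields. Kala--Yatsyna \cite{KY2} then treated all degrees up to $5$ by an extensive computation, and proved finiteness in each fixed degree; see \cite{KKL} for other base fields. The paper \cite{KY2} also lists the eight fields of degree at most $5$ in which $2\OK^+$ consists of sums of squares, and tentatively conjectures that there are no others. Theorem \ref{Th:squares} confirms this for odd discriminants.

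Like Siegel, we study a smallest integer $\ell$ outside a known subfield. The new step is to represent an element that is \emph{not} totally positive, after multiplying it by a unit. In Section \ref{Sec:units}, Hilbert reciprocity shows that one of $\ell\pm2$ is a nonunit when $\ell$ is small. We also show that every nonunit breaks into pieces. In the main case there are three pieces, and they are usually smaller than $\ell$. The exceptions are controlled by trace inequalities, which we prove in Section \ref{Sec:aux} by Smyth's method of auxiliary functions \cite{Sm1}. These require the numerical minimization of a few explicit convex functions of one variable, but no tables of fields. The descent occupies Sections \ref{Sec:large} and \ref{Sec:small}, and the results above are deduced in Section \ref{Sec:proofs}.

We have not been able to classify the fields of even discriminant in which $2\OK^+$ consists of sums of squares. There, $2\alpha$ can be a sum of two squares without $\alpha$ being represented by any $\Z$-form, and our descent does not apply. In particular, our results do not include the even discriminant case of \cite{KKOY}.

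\section{Preliminaries}

Let $K$ be totally real of degree $d$. We write $x\succ y$ if $x-y$ is totally positive, and $x\succeq y$ if equality is also allowed. We use the normalized trace and norm
\[
T(x)=\tfrac1d\operatorname{Tr}_{K/\Q}(x),\qquad N(x)=|\mathrm N_{K/\Q}(x)|^{1/d}.
\]
For nonzero $x\in\OK$ we have $T(x^2)\ge N(x)^2\ge1$. For $x,y\succ0$, H\"older's inequality gives $N(x+y)\ge N(x)+N(y)$. We regard $K\otimes\R$ as a Euclidean space with inner product $T(xy)$.

The distance from $a\in\R$ to the nearest integer is denoted by $\|a\|$. Considering three points on $\R/\Z$ gives
\begin{equation}\label{eq:circle}
\|a\|+\|b\|+\|a+b\|\le1.
\end{equation}
Let $\varphi=(1+\sqrt5)/2$, and let $\rho_1,\rho_2,\rho_3$ be the conjugates of $\rho$, i.e., the roots of $x^3+x^2-2x-1$.

\begin{theorem}[Smyth \cite{Sm1,Sm2}]\label{Th:Smyth}
A totally positive algebraic integer $\alpha$ with $T(\alpha)\le1.77$ is $1$, $\varphi^{\pm2}$, $\rho_i^2$, or a root of $x^4-7x^3+13x^2-7x+1$ or $x^4-7x^3+14x^2-8x+1$. The corresponding values of $T(\alpha)$ are $1,\frac32,\frac53,\frac74,\frac74$.
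\end{theorem}

We say that a $\Z$-form $Q$ has \emph{weight at least $\kappa$} if $Q=\sum c_j\lambda_j^2$ with nonzero integral linear forms $\lambda_j$ and positive rational numbers $c_j$ satisfying $\sum c_j\ge\kappa$. For $Q$ of rank $r$, put
\[
\kappa(Q)=r(\det Q)^{1/r}/\gamma_r.
\]
Here $\gamma_r$ is Hermite's constant, and $\det Q$ is normalized to be $1$ for the sum of $r$ squares. We write $E_8$ for the $\Z$-form of minimum $1$ attached to that root lattice. The estimate in part (b) below is a classical one, cf.\ \cite{BC}.

\begin{lemma}\label{Lemma:weight}
Let $Q$ be a $\Z$-form of rank $r$.
\begin{enumerate}
\item If $r\le5$, then one of the following holds with nonzero integral linear forms $\lambda_i$:
\[
Q=\lambda_1^2;\qquad Q=\lambda_1^2+\lambda_1\lambda_2+\lambda_2^2\ \text{ with }\lambda_1+\lambda_2\ne0;\qquad 2Q=\lambda_1^2+\dots+\lambda_k^2\ \text{ with }k\ge4.
\]
In the last case, $\sum\lambda_i$ is divisible by $2$.
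\item $Q$ has weight at least $\kappa(Q)$. We have $\kappa(Q)^2\ge4.68$ for $r=6$, and $\kappa(Q)^2\ge4.55$ for $r=7$. For $r\ge8$ we have $\kappa(Q)^2\ge4.41$, except that $\kappa(E_8)=2$.
\end{enumerate}
In particular, $Q$ has weight at least $2$ whenever $r\ge3$.
\end{lemma}

\begin{proof}
(a) By the theorem of Mordell and Ko \cite{Ko}, a classical $\Z$-form of rank at most $5$ is a sum of squares of integral linear forms. Thus $2Q=\sum_{i=1}^k\lambda_i^2$, and $\sum\lambda_i$ takes only even values. If $k\le3$, pad with zero forms and write $2Q$ as the sum of the squares of the four forms $(\lambda_1\pm\lambda_2\pm\lambda_3)/2$. If none of these vanishes, we are in the third case. Otherwise, after changing signs, $\lambda_1+\lambda_2+\lambda_3=0$ and $Q=\lambda_1^2+\lambda_1\lambda_2+\lambda_2^2$. This is a square if some $\lambda_i$ is zero.

(b) By Voronoi's reduction theory \cite[Ch.~7]{Mar}, $Q=\sum c_j\lambda_j^2$, where the coefficient vectors of the $\lambda_j$ are minimal vectors of a single positive definite matrix $S$. Identifying $Q$ with its Gram matrix, we get
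\[
\sum c_j=\frac{\operatorname{tr}(QS)}{\min S}\ge\frac{r(\det Q\det S)^{1/r}}{\min S}\ge\kappa(Q).
\]
Since $\min Q\ge1$, we have $\kappa(Q)\ge r/\gamma_r^2$. This suffices for $r=6,7$, as $\gamma_6^6=64/3$ and $\gamma_7^7=64$. The integer $\det(2Q)$ is at least $2$ for $r=8,9$, unless $Q$ is equivalent to $E_8$. The remaining claims follow from $\gamma_8=2$ and Blichfeldt's bound $\gamma_r\le\frac2\pi\Gamma(2+\frac r2)^{2/r}$ \cite{Bl}, which gives $\gamma_9<2.25$ and $\gamma_r<r/4.2$ for $r\ge10$.
\end{proof}

\begin{lemma}\label{Lemma:F}
Let $F$ be $\Q$, $\Q(\sqrt5)$ or $\Q(\rho)$.
\begin{enumerate}
\item Every $f\in\OF\setminus\Z$ satisfies $T(f^2)\ge\frac32$ and $T(f^2)+\|T(f)\|\ge2$. Hence also $T(f^2)+\frac12\|T(f)\|\ge\frac74$.
\item The squared covering radius of $\OF$ is at most $\frac{53}{84}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $V=T(f^2)-T(f)^2$. In $\Q(\sqrt5)$, either $(V,\|T(f)\|)=(\frac54,\frac12)$ or $V\ge5$. In $\Q(\rho)$, the form $V$ makes $\OF/\Z$ a hexagonal lattice with minimal vectors $\pm\rho_i$. So either $(V,\|T(f)\|)=(\frac{14}9,\frac13)$ or $V\ge\frac{14}3$.

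(b) For the first two fields, orthogonalization gives the bounds $\frac14$ and $\frac9{16}$. For $\Q(\rho)$, the vectors $1,\rho_1,\rho_2,\rho_3$ have sum zero and negative inner products, so they form an obtuse superbase \cite{CS}. By symmetry, every Delaunay cell is congruent to the simplex with vertices $0,1,1+\rho_1,-\rho_3$. Its circumcenter is $\frac12+\frac27(\rho_1-\rho_3)$, of squared length $\frac{53}{84}$.
\end{proof}

\section{Units and nonunits}\label{Sec:units}

In Sections \ref{Sec:units}--\ref{Sec:small} we work towards a contradiction under the following assumption:
\begin{equation}\label{star}
\fbox{\parbox{0.82\textwidth}{$K$ is a totally real number field other than $\Q$, $\Q(\sqrt5)$ and $\Q(\rho)$, and every element of $\OK^+$ is represented by some $\Z$-form.}}\tag{$\star$}
\end{equation}
Let $F$ be the subfield generated by those of $\sqrt5$ and $\rho$ that lie in $K$, and put $\cN=\OK\setminus F$. For $d\le43$, part (a) of the next theorem is essentially contained in \cite{KY1}.

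\begin{theorem}\label{Th:structure}
Suppose \eqref{star}. Then:
\begin{enumerate}
\item $K$ has units of all signatures.
\item Every nonzero nonunit $\beta\in\OK$ has $N(\beta)>1.88$ and is of one of the following types, with $\xi$ and all $x_i$ in $\OK\setminus\{0\}$:
\begin{enumerate}[(A),font=\normalfont]
\item $\beta=\xi(x_1^2+x_1x_2+x_2^2)$, where $x_1+x_2+x_3=0$;
\item $2\beta=\xi(x_1^2+\dots+x_k^2)$, where $k\ge4$ and $\sum x_i\in2\OK$;
\item $\beta=\xi Q(v)$, where $Q$ is a $\Z$-form of rank $r\ge6$ and the coordinates of $v\in\OK^r$ are linearly independent over $\Q$.
\end{enumerate}
\item If $x-2$ and $x+2$ are both units, then $x^2\succ4$.
\item $F$ is $\Q$, $\Q(\sqrt5)$ or $\Q(\rho)$, so $\cN\ne\emptyset$. Every $x\in\cN$ has $T(x^2)>1.77$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\alpha=Q(v)\in\OK^+$ be a nonsquare. After passing to a basis of the group generated by the coordinates of $v$, we may assume that they are linearly independent. By Lemma \ref{Lemma:weight}, $\alpha$ is of type (A), (B) or (C) with $\xi=1$. In type (A), the identity
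\[
4\alpha^3=27(x_1x_2x_3)^2+\prod_{i<j}(x_i-x_j)^2
\]
gives $N(\alpha)\ge(27/4)^{1/3}>1.88$. In the other types the weight is at least $2$, so $N(\alpha)\ge2$. Hence totally positive units are squares, which is equivalent to (a).

For (b), take a nonunit divisor $\alpha$ of $\beta$ with $N(\alpha)$ minimal. By (a) we may take $\alpha\succ0$, and by minimality $\alpha$ is not a square. Put $\xi=\beta/\alpha$.

For (c), the unit $u=x^2-4$ is a square modulo $4$, so $K(\sqrt u)/K$ is unramified at all finite places. Thus the Hilbert symbol $(u,\varepsilon)$ is trivial at all finite places for every unit $\varepsilon$. Choose $\varepsilon$ negative at exactly one embedding $\sigma$. The product formula then gives $\sigma(u)>0$.

For (d), the element $\varphi^2-\rho$ of the sextic field $\Q(\sqrt5,\rho)$ has norm $-29$. If $\alpha$ is a root of one of the quartics in Theorem \ref{Th:Smyth}, then $3-\alpha$ has norm $-11$ or $-5$. Since $29^{1/6}$ and $11^{1/4}$ are less than $1.88$, none of these elements lies in $K$. So $T(x^2)\le1.77$ forces $x\in\{0,\pm1,\pm\varphi^{\pm1},\pm\rho_i\}$, and then $x\in F$.
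\end{proof}

For each nonunit we fix one such expression. In types (B) and (C), we obtain
\begin{equation}\label{eq:weight2}
\beta=\sum c_jw_j,\qquad w_j\in\OK,\quad w_j/\beta\succ0,\quad c_j>0,\quad\sum c_j\ge2,
\end{equation}
where each $w_j$ is $\xi$ times a square.

In type (A), we call $\beta_1=-\xi x_2x_3$, $\beta_2=-\xi x_3x_1$ and $\beta_3=-\xi x_1x_2$ the \emph{pieces} of $\beta$. They are nonzero and satisfy $\sum_{i<j}\beta_i\beta_j=0$. In particular, if $\beta\in\cN$, then at most one piece lies in $F$. Moreover,
\begin{equation}\label{eq:pieces}
\sum\beta_i=\beta,\qquad\sum\beta_i^2=\beta^2,\qquad\sum(\beta_i-1)^2=(\beta-1)^2+2,
\end{equation}
and $\beta-\beta_i=\xi x_i^2$ gives
\begin{equation}\label{eq:ratio}
0\prec(\beta-\beta_i)/\beta\preceq\tfrac43.
\end{equation}
Finally, the identity $(\beta-\beta_1)(\beta+3\beta_1)=(\beta_2-\beta_3)^2$ shows:
\begin{equation}\label{eq:gap}
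\text{if a piece of $\beta$ is a positive rational integer, then $\beta$ has no conjugate in $(-3,1)$.}
\end{equation}

\section{Auxiliary functions}\label{Sec:aux}

Put $q(x)=x^2-3x+1$, $g_1(x)=x^3-4x^2+3x+1$ and $g_2(x)=x^3-5x^2+6x-1$. Their roots are $\varphi^{\pm2}$, $1-\rho_i$ and $\rho_i^2$, respectively. The roots of $g_1(x^2-x)$ are $-\rho_i$ and $1+\rho_i$. Define
\begin{align*}
H_1(x)&=x-0.95\log|x|-0.57\log|x-1|-0.07\log|x-2|-0.19\log|g_1(x)|,\\
H_2(x)&=x-0.73\log|x|-0.56\log|x-1|-0.2\log|x-2|-0.33\log|q(x)|,\\
H_3(x)&=x^2-\tfrac23x-1.51\log|x|-2.45\log|x-1|-1.33\log|(x-2)q(x)|-0.42\log|g_2(x)|,\\
H_4(t)&=H_3(t+t^{-1}-2)+H_3(3-t)+\tfrac23(3-t)+0.7\log|t|.
\end{align*}

\begin{lemma}\label{Lemma:numerical}
Wherever the functions are defined:
\begin{enumerate}
\item $H_1(x)>1.425$ for $x\ge-\frac14$; $H_2(x)>1.65$ for $x>0$; and $H_3(x)>3.6$ for $x\notin(-4,0)$.
\item For $s>0$ and $z=(s+2)(s+3)$, we have
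\[
H_2(-\tfrac43s)+1.05H_1(z)>3.16,\qquad H_2(-\tfrac12s)+\tfrac12H_1(z)>2.38.
\]
\item $H_4(t)>8.5$ for $t\notin(3,7)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $H_1,H_2,H_3$ are convex on each interval free of singularities. On such an interval, a lower bound is therefore certified by two tangent lines, one on each side of the minimum. The following tables give, for each interval, the approximate position of the minimum and a lower bound for its value. The entries $-\frac14$ and $-4$ are endpoints.
\[
\begin{array}{c|ccccccc}
x&-1/4&-0.216&0.454&1.31&1.865&2.30&3.445\\\hline
H_1&1.67&1.426&1.4255&1.96&1.53&1.426&1.438
\end{array}
\]
\[
\begin{array}{c|ccccc}
x&0.196&0.602&1.555&2.23&3.57\\\hline
H_2&1.652&1.689&1.651&1.93&1.655
\end{array}
\]
\[
\begin{array}{c|ccccccccc}
x&-4&0.110&0.247&0.615&1.411&1.693&2.296&3.022&3.49\\\hline
H_3&3.614&3.605&4.16&3.607&3.602&3.63&3.94&3.63&3.69
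\end{array}
\]
This proves (a). Both functions in (b) are convex for $s>0$, since the polynomials under the logarithms have only real, nonpositive roots in $s$. Their minima are $3.17\ldots$ near $s=0.41$ and $2.39\ldots$ near $s=0.59$.

For (c), put $y=t+t^{-1}-2$, and first let $0<t<3$. We claim that $H_4$ is convex in $\log t$ between its singularities. With respect to $\log t$, the second derivative of $y^2-\frac23y-1.51\log y$ is
\[
4y^2+\tfrac{34}3y-\tfrac43+3.02/y>10,
\]
and that of $(3-t)^2$ is at least $-\frac94$. The terms $-\log|y-a|$ with $a>0$ are convex. The term $-\log|t-a|$ has second derivative $at/(t-a)^2$. This is nonnegative for $a\ge0$, and at least $-\frac14$ for the single negative $a$ that occurs. The claim follows, and the fifteen intervals give:
\[
\begin{array}{c|cccccccc}
t&0.1875&0.207&0.246&0.292&0.318&0.482&0.614&0.72\\\hline
H_4&8.53&8.6&9.3&9.6&10.1&9.8&9.4&8.8
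\end{array}
\]
\[
\begin{array}{c|ccccccc}
t&1.35&1.495&1.625&1.897&2.30&2.78&2.916\\\hline
H_4&8.6&9.0&9.0&12.3&8.7&10.4&8.55
\end{array}
\]
For the remaining $t$, note that $H_3'(-4)<-6$, so $H_3(x)>3.6-6(x+4)$ for $x\le-4$. If $t\ge7$, then $H_3(y)\ge H_3(\frac{36}7)>10$ and the other terms have a positive sum. If $t=-a<0$, then $\log a\ge1-1/a$ gives
\[
H_4(t)>9.2+6(a+a^{-1}-2)+\tfrac23a+0.7\log a>9.\qedhere
\]
\end{proof}

\begin{proposition}\label{Prop:trace}
Suppose \eqref{star}, and let $\ell,y\in\cN$.
\begin{enumerate}
\item $T(\ell^2)>1.425+|T(\ell)|$.
\item Assume that $\beta=\ell+2$ is a nonunit that is not totally positive, and that $T(\beta)>0$. If $\beta$ is of type \textup{(B)} or \textup{(C)}, then $T(\ell^2)>2.725$. If it is of type \textup{(A)}, then its pieces satisfy
\[
T(\beta_i)<T(\ell^2)-1.146+0.05\,T(\ell^2-\ell).
\]
\item If $y$ has no conjugate in $(-4,0)$, then $T(y^2-\frac23y)>3.6$.
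\item Let $y=t+t^{-1}-2$ for a unit $t$ with no conjugate in $(3,7)$. Then
\[
T(y^2-\tfrac23y)+T((3-t)^2)>8.5.
\]
If $t^{-1}$ also has no conjugate in $(3,7)$, then $T((y-1)(y-2))>3.5$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a nonzero $x\in\OK$, the average of $\log|\sigma(x)|$ over the embeddings $\sigma$ is nonnegative, and it is zero for units. No root of the polynomials listed above lies in $\cN$. So averaging $H_1(\ell^2\mp\ell)$, $H_3(y)$ and $H_4(t)$ over the embeddings proves (a), (c) and the first part of (d).

In the second part of (d), the conjugates of $y$ lie in $(-\infty,-4]\cup[0,\frac43]\cup[\frac{36}7,\infty)$. On this set,
\[
(y-1)(y-2)-2\log|y(y-1)^2|>3.5.
\]
Indeed, on the middle interval $(y-1)(y-2)\ge-\frac29$ and $y(y-1)^2\le\frac4{27}$. On the two rays the function is monotone and exceeds $4$ at the endpoints. Now average.

For (b), put $z=\ell^2-\ell$. An integer with the signature of $\beta$ is nonzero and not totally positive, so it is not a singularity of $H_2$. Note also that $H_2$ is increasing and convex on $(-\infty,0)$.

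In type (A), let $w=\beta-\beta_i$. At every embedding,
\[
H_2(w)+1.05H_1(z)>1.65+1.05\cdot1.425>3.146.
\]
Where $\beta>0$, this is Lemma \ref{Lemma:numerical}(a). Where $\beta=-s<0$, it follows from \eqref{eq:ratio} and Lemma \ref{Lemma:numerical}(b). Averaging gives $T(w)+1.05\,T(z)>3.146$, which is the claim.

In the other types, use \eqref{eq:weight2} with $\kappa=\sum c_j$. Where $\beta<0$, Jensen's inequality gives $\kappa^{-1}\sum c_jH_2(w_j)\ge H_2(\beta/\kappa)\ge H_2(\beta/2)$. As before, we obtain
\[
\tfrac12T(\beta)+\tfrac12T(z)\ge\kappa^{-1}T(\beta)+\tfrac12T(z)>1.65+\tfrac12\cdot1.425.
\]
The left side equals $1+\frac12T(\ell^2)$.
\end{proof}

\section{Fields without small elements}\label{Sec:large}

We measure the size of an integer by
\[
p(x)=T(x^2)+\tfrac12\|T(x)\|,
\]
and put $P=\min_{x\in\cN}p(x)$ and $\theta=P-\frac14$. Let $x^\perp$ be the component of $x$ orthogonal to $F$. Since $\cN+\OF=\cN$, Lemma \ref{Lemma:F}(b) gives
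\begin{equation}\label{eq:theta}
T(x^2)\ge\theta\quad\text{and}\quad T((x^\perp)^2)\ge\theta-\tfrac{53}{84}\qquad\text{for all }x\in\cN.
\end{equation}
The aim of this section is the following bound.

\begin{theorem}\label{Th:large}
Suppose \eqref{star}. Then $P\le2.75$, and every $\ell\in\cN$ with $p(\ell)=P$ has $T(\ell^2)\le2.7$.
\end{theorem}

This is clear if $P<2.7$. For the rest of the section we assume $P\ge2.7$, i.e., $\theta\ge2.45$. We first show that, with one kind of exception, nonunits are large.

\begin{proposition}\label{Prop:nonunit}
Let $\beta\in\cN$ be a nonunit, $B=T(\beta)$ and $Y=T((\beta-1)^2)$. Assume that $B\le\frac52$ or $P\le4$. Then either $\beta$ is of type \textup{(A)} and has a positive rational integer as a piece, or
\begin{equation}\label{eq:standard}
Y\ge2P-\tfrac34-\tfrac12\|B\|.
\end{equation}
\end{proposition}

\begin{proof}
We have $Y=T((\beta-3)^2)+4B-8\ge P-\frac12\|B\|+4B-8$. So we may assume that
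\begin{equation}\label{eq:B}
4B<\theta+\tfrac{15}2,\qquad\text{and hence}\qquad B\le\tfrac{45}{16}.
\end{equation}

\emph{Type} (A). If all pieces lie in $\cN$, then \eqref{eq:pieces} gives $Y+2\ge3\theta$, which suffices. If $\beta_1=f\in F$, then \eqref{eq:pieces} and \eqref{eq:circle} give
\begin{equation}\label{eq:onepiece}
Y\ge2P-\tfrac52+T((f-1)^2)+\tfrac12\|B-T(f)\|.
\end{equation}
Unless $f$ is a positive rational integer, Lemma \ref{Lemma:F}(a) yields $T((f-1)^2)+\frac12\|T(f)\|\ge\frac74$, and \eqref{eq:standard} follows.

\smallskip
\emph{Type} (B). Put $w_{ij}=\xi x_ix_j$. With Kronecker's $\delta_{ij}$, we have
\[
\Sigma:=\sum_{i,j}T((w_{ij}-\delta_{ij})^2)=4(Y+B)+k-4.
\]
By \eqref{eq:B}, $B-\frac52\le\frac14+\frac12\|B\|$. It therefore suffices to prove $\Sigma\ge8\theta+k+6$.

Call $i$ and $j$ equivalent if $x_i/x_j\in F$. In each row of $(w_{ij})$, the entries in $F$ occupy exactly one class or none. Since $\beta\notin F$, neither a whole row nor the whole diagonal lies in $F$. Let $n$ be the number of entries in $\cN$. We call the matrix \emph{special} if a principal block of size $k-1$ lies in $F$; then $n=2k-1$. If it is not special and some class has size at least $k-1$, then $n\ge(k-1)^2+1$. In all other cases $n\ge2k$.

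For $k\ge5$ we thus have $n\ge8$. At most $k$ terms of $\Sigma$ vanish, so $\Sigma\ge8\theta+k^2-k-8\ge8\theta+k+6$.

Let $k=4$. If the matrix is special, with block $\{1,2,3\}$, then $\sum x_j\in2\OK$ gives $w_{i4}\in2\cN+\OF$ for $i\le3$. By \eqref{eq:theta}, $T(w_{i4}^2)\ge4(\theta-\frac{53}{84})\ge2\theta$. Hence $\Sigma\ge13\theta\ge8\theta+10$.

Suppose that it is not special. If $w_{ii}=1$, then row $i$ has at least two entries in $\cN$, and $2\beta=\sum_jw_{ij}^2$. This gives $B\ge1+\theta$, contrary to \eqref{eq:B}. So no term of $\Sigma$ vanishes, and $n\ge10$ implies $\Sigma\ge10\theta+6\ge8\theta+10$.

If $n\le9$, there must be two classes of size two, say $\{1,2\}$ and $\{3,4\}$, with $w_{13},w_{14},w_{23},w_{24}\in F$. If these four entries are not all $\pm1$, then $w_{13}w_{24}=w_{14}w_{23}$ shows that at least two of them are not. Lemma \ref{Lemma:F}(a) then gives $\Sigma\ge8\theta+10$. If all four are $\pm1$, then $\beta=w_{11}+w_{33}$ and $w_{11}w_{33}=1$. Hence
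\[
Y=T((w_{11}-1)^2)+T((w_{33}-1)^2)+1\ge2\theta+1,
\]
which gives \eqref{eq:standard} directly.

\smallskip
\emph{Type} (C). We have $T(\beta^2)=Y+2B-1$, and $2B-\frac12\|B\|$ increases with $B$. By \eqref{eq:B}, it suffices to prove
\begin{equation}\label{eq:C}
T(\beta^2)\ge\max\bigl(2\theta+\tfrac72,\ \tfrac{21}8\theta+\tfrac{31}{16}\bigr).
\end{equation}
Write $Q=\sum c_j\lambda_j^2$ and $v_j=\xi\lambda_j(v)v$. Then
\[
\beta^2=\sum_jc_jQ(v_j)=\sum_{i,j}c_ic_j\lambda_i(v_j)^2.
\]
For $Q=E_8$, take $c_j=\frac1{60}$ and let the $\lambda_j$ correspond to the $120$ pairs of roots. For fixed $j$, the roots with $\lambda_i(v_j)\in F$ form a simply laced root system of rank at most $3$, so there are at most $6$ such pairs. Thus $T(\beta^2)\ge120\cdot114\,\theta/60^2=3.8\,\theta$, which proves \eqref{eq:C}.

For the other $Q$, take $\sum c_j\ge\kappa(Q)\ge2.1$. We estimate $T(Q(v_j))$ in two ways. First, the coordinates of $v_j^\perp$ generate a group of rank at least $3$. Passing to a basis of this group replaces $Q$ by a $\Z$-form of that rank, which has weight at least $2$. By \eqref{eq:theta}, $T(Q(v_j))\ge T(Q(v_j^\perp))\ge2(\theta-\frac{53}{84})$. Hence $T(\beta^2)\ge4.2(\theta-\frac{53}{84})$, which proves \eqref{eq:C} for $\theta\ge2.92$.

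Second, enlarge the form $T(x^2)$ as follows. Multiply it by $\theta$ on $\Q$. On the trace-zero part of $F$, multiply it by $\frac35\theta$ if $F=\Q(\sqrt5)$ and by $\frac47\theta$ if $F=\Q(\rho)$. Leave it unchanged on $F^\perp$. By \eqref{eq:theta} and the proof of Lemma \ref{Lemma:F}(a), the new form has minimum at least $\theta$ on $\OK$. All factors are at least $1$, so the determinant of any sublattice grows by a factor of at most $D=\frac{16}{49}\theta^3$. The original Gram matrix $S$ of the coordinates of $v_j$ thus has $\det S\ge(\theta/\gamma_r)^r/D$, and
\[
T(Q(v_j))=\operatorname{tr}(QS)\ge r(\det Q\det S)^{1/r}\ge\kappa(Q)\,\theta D^{-1/r}.
\]
Since $D>4.8$, Lemma \ref{Lemma:weight}(b) gives
\[
T(\beta^2)\ge\kappa(Q)^2\theta D^{-1/r}\ge4.68\,\theta D^{-1/6}>5.63\sqrt\theta.
\]
This implies \eqref{eq:C} at $\theta=2.45$ and $\theta=2.92$, and by concavity between these values.
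\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:large}]
Let $p(\ell)=P$, $\tau=T(\ell^2)$ and $\mu=T(\ell)$. By minimality, $|\mu|\le\frac12$, so $P=\tau+\frac12|\mu|$. We show that $\tau\le\frac52$, which gives both claims.

By Theorem \ref{Th:structure}(c), one of $2+\ell$, $2-\ell$ and $\ell$ is a nonunit. It has $B\le\frac52$ and $Y\le\tau+1+2|\mu|$. By \eqref{eq:standard} or \eqref{eq:onepiece}, it also has $Y\ge2P-\frac52$. Hence $\tau\le4$, and $\ell^2\succ4$ is impossible. After changing the sign of $\ell$, we may therefore assume that $\beta=\ell+2$ is a nonunit.

If \eqref{eq:standard} holds for $\beta$, then $\tau\le\frac74+2\mu-\frac12|\mu|\le\frac52$. Otherwise some piece, say $\beta_1$, is a positive rational integer. If $\beta_1\ge2$, then $T(\beta^2)\ge4+2\theta$ by \eqref{eq:pieces}, and so $\tau\le2$. It remains to rule out $\beta_1=1$.

In that case \eqref{eq:onepiece} gives $\tau\le\frac72+2\mu-\frac32|\mu|$. Consequently, with $y=\ell+1$,
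\begin{equation}\label{eq:apriori}
P\le4,\qquad T((y-1)(y-2))=\tau-\mu\le\tfrac72,\qquad T(y^2)\le\tfrac{23}4.
\end{equation}
We have $(\beta_2+1)(\beta_3+1)=1$. So $t=\beta_2+1\in\cN$ is a unit, and $y=t+t^{-1}-2$.

Suppose that $4-t$ is a unit. By Theorem \ref{Th:structure}(c), $t$ has no conjugate in $[0,4]$, so $(y-\frac94)(y+4)\succeq0$. But this element has negative trace, by \eqref{eq:apriori} and $T(y)\le\frac32$. Hence $4-t$ is a nonunit, and by symmetry so is $4-t^{-1}$. Denote their invariants by $B_1,Y_1$ and $B_2,Y_2$. Then
\[
B_1+B_2=5-\mu,\qquad Y_1+Y_2=\tau+7,\qquad T(y^2-\tfrac23y)=\tau+\tfrac43\mu+\tfrac13.
\]
We apply Proposition \ref{Prop:nonunit} to both. By \eqref{eq:gap}, if \eqref{eq:standard} fails for $4-t^{\pm1}$, then $t^{\pm1}$ has no conjugate in $(3,7)$.

If \eqref{eq:standard} holds for both, then adding and using \eqref{eq:circle} gives $\tau+7\ge4P-2+\frac12|\mu|$, i.e., $\tau\le3-\frac56|\mu|$. Thus $T(y^2-\frac23y)\le\frac{10}3+\frac14<3.6$, contradicting Proposition \ref{Prop:trace}(c).

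If it fails for exactly one, say $4-t$, then Proposition \ref{Prop:trace}(d) gives $\tau+\frac43\mu+\frac13+Y_1>8.5$. So $Y_1>8-\tau-\mu$, and $Y_2<2\tau+\mu-1\le2P-1$. This contradicts \eqref{eq:standard} for $4-t^{-1}$.

If it fails for both, then the second part of Proposition \ref{Prop:trace}(d) contradicts \eqref{eq:apriori}.
\end{proof}

\section{Fields with small elements}\label{Sec:small}

We now run the descent from the element provided by Theorem \ref{Th:large}.

\begin{theorem}\label{Th:small}
No field satisfies \eqref{star}.
\end{theorem}

Suppose \eqref{star}. Call $\ell\in\cN$ \emph{centered} if $|T(\ell)|\le\frac12$ and $\ell+2$ is a nonunit. A centered $\ell$ is \emph{definite} if $\ell+2\succ0$, and \emph{mixed} otherwise. By Theorem \ref{Th:structure}(c), every $x\in\cN$ with $T(x^2)\le4$ has a centered representative $\ell\in\pm x+\Z$. It satisfies $|T(\ell)|=\|T(x)\|$ and $p(\ell)\le p(x)$.

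Proposition \ref{Prop:trace}(b) applies only to mixed elements, so we treat the definite ones first.

\begin{lemma}\label{Lemma:definite}
Every definite $\ell$ has $T(\ell)>0.425$. If a definite element exists, then there is a mixed element $\ell'$ with $p(\ell')\le\frac94$.
\end{lemma}

\begin{proof}
Let $\beta=\ell+2\succ0$, so $T(\beta)\le\frac52$. Suppose that $\beta$ has an expression \eqref{eq:weight2}. By Theorem \ref{Th:Smyth}, $T(w_j)\ge\frac32$ unless $w_j=1$. The inequality is strict when $w_j\notin F$, which happens for some $j$. So the terms $w_j=1$ have total weight greater than $1$. Then $\beta-1\in\cN$ is totally positive with $T(\beta-1)\le\frac32$, contradicting the same theorem.

Hence $\beta$ is of type (A), and $2\beta=\xi(x_1^2+x_2^2+x_3^2)$. One summand has $T(\xi x_i^2)\le\frac53$, so it is a square by Theorem \ref{Th:Smyth}. Thus $\xi$ is a square, and we may take $\xi=1$. At least two of the $x_i$ lie in $\cN$. By Theorem \ref{Th:structure}(d), the third has $T(x_i^2)<5-2\cdot1.77<\frac32$, so it is $\pm1$. Therefore
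\[
\ell=\Pi(\eta)\quad\text{for some }\eta\in\cN,\qquad\text{where }\Pi(x)=x^2-x-1.
\]
Proposition \ref{Prop:trace}(a) now gives $1+T(\ell)=T(\eta^2-\eta)>1.425$.

Replacing $\eta$ by $1-\eta$ if necessary, assume $T(\eta)\le\frac12$. From $T(\eta^2-\eta)\le\frac32$ and $T(\eta^2)>1.77$, we get $T(\eta)>0$, $T(\eta^2)\le2$ and $p(\eta)\le\frac94$. One of $\pm\eta$ is centered. If it is mixed, we are done. Otherwise it has positive trace by the first assertion, so it is $\eta$, and we repeat the construction with $\eta$.

Suppose that this never stops. Only finitely many $x\in\OK$ have $T(x^2)\le2$, so some centered $\eta$ is a periodic point of $\Pi$, as are all its conjugates. Now $\Pi$ maps $\R$ into $[-\frac54,\infty)$ and maps $I=[-\frac54,\frac{29}{16}]$ into itself. Also, $\Pi(x)<x$ for $\frac{29}{16}<x<1+\sqrt2$, and $\Pi(x)>x$ for $x>1+\sqrt2$. So every real periodic point lies in $I$ or equals $1+\sqrt2$. The latter is excluded by $T(\eta)\le\frac12$.

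By Kronecker's theorem, $\eta$ is conjugate to $2\cos(2\pi/n)$ for some $n$. The upper end of $I$ forces $2\le n\le14$, and the lower end leaves $n\in\{3,4,6,10,14\}$. Then $\eta\in F$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:small}]
By Theorem \ref{Th:large} and Lemma \ref{Lemma:definite}, mixed elements exist. Choose a mixed $\ell$ with $P^*=p(\ell)$ minimal, and put $\tau=T(\ell^2)$, $\mu=T(\ell)$ and $\beta=\ell+2$. If definite elements exist, then $P^*\le\frac94$; otherwise $P^*=P$. In both cases $P^*\le2.75$ and $\tau\le2.7$.

By Proposition \ref{Prop:trace}(b), $\beta$ is of type (A). Put $m_i=T(\beta_i)$ and $s_i=T((\beta_i-1)^2)$. Then \eqref{eq:pieces} and the same proposition give
\begin{gather}
\sum m_i=2+\mu,\qquad\sum s_i=\tau+3+2\mu,\label{eq:sums}\\
m_i<\tau-1.146+0.05(\tau-\mu).\label{eq:means}
\end{gather}
No piece is a positive rational integer. Otherwise \eqref{eq:gap} and Proposition \ref{Prop:trace}(c), with $y=\ell+1$, would give $3.6<\tau+\frac43\mu+\frac13\le P^*+\frac34\le3.5$.

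Call $\beta_i$ \emph{exceptional} if $p(\beta_i-1)=s_i+\frac12\|m_i\|<P^*$. An exceptional piece is of one of two kinds. A piece of the first kind lies in $\OF\setminus\Z$; there is at most one such piece. A piece of the second kind lies in $\cN$, and its centered representative is definite. In that case Lemma \ref{Lemma:definite} and Proposition \ref{Prop:trace}(a) give
\begin{equation}\label{eq:second}
\|m_i\|>0.425,\qquad s_i>1.425+|1-m_i|.
\end{equation}
By Lemma \ref{Lemma:F}(a) and \eqref{eq:second}, both kinds satisfy
\begin{equation}\label{eq:exceptional}
s_i\ge\tfrac32,\qquad s_i+|1-m_i|\ge2.
\end{equation}
We distinguish three cases, using $P^*\ge\tau+\frac12\mu$ throughout.

\smallskip
\emph{No exceptional piece.} By \eqref{eq:sums},
\[
2\tau\le3+\tfrac12\mu+\tfrac12\sum\|m_i\|.
\]
So $\tau\le2$, and \eqref{eq:means} gives $m_i<1$ for all $i$. Then $\sum\|m_i\|\le\sum(1-m_i)=1-\mu$, whence $\tau\le\frac74$. This contradicts Theorem \ref{Th:structure}(d).

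\smallskip
\emph{Exactly one exceptional piece}, say $\beta_1$. By \eqref{eq:sums},
\begin{equation}\label{eq:one}
\tau\le3+\mu-s_1+\tfrac12(\|m_2\|+\|m_3\|).
\end{equation}
Thus $\tau-\mu\le2$, and \eqref{eq:means} gives $m_i<\tau-1$ for all $i$. If $m_1\ge1$, then $s_1\ge3-m_1$, and \eqref{eq:one} yields $\tau\le m_1+1$, a contradiction.

So $m_1<1$. Put $\delta=\max(0,\frac12-m_1)$. Then $s_1\ge1+m_1+\delta$ by \eqref{eq:exceptional}, and $m_2+m_3\le2+\delta$. We may assume $m_2\le m_3$. Considering the three positions of $1$ relative to $m_2$ and $m_3$, we get
\[
m_2+\tfrac12(|1-m_2|+|1-m_3|)\le1+\delta.
\]
Now \eqref{eq:one} gives
\[
\tau\le m_2+m_3-\delta+\tfrac12(|1-m_2|+|1-m_3|)\le m_3+1,
\]
again a contradiction.

\smallskip
\emph{At least two exceptional pieces}, say $\beta_1$ and $\beta_2$, with $\beta_1$ of the second kind. Then $P^*\le\frac94$, and \eqref{eq:means} gives
\begin{equation}\label{eq:two}
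m_i-1<0.217-0.525|\mu|-0.05\mu\le0.217.
\end{equation}
So a piece of the first kind has $m_i\le1$, because $m_i\in\frac12\Z\cup\frac13\Z$. A piece of the second kind has $m_i<0.575$. Put $p_i=s_i+\frac12|1-m_i|$. By \eqref{eq:exceptional} and \eqref{eq:second},
\[
p_i\ge\max(1.75,\ 1.5+\tfrac12m_i)\qquad\text{and}\qquad p_i\ge\max(2.0625,\ 1.775+\tfrac12m_i)
\]
for the first and the second kind, respectively. On the other hand, with $b=\max(0,m_3-1)$, equation \eqref{eq:sums} gives
\[
p_1+p_2+p_3=\tau+\tfrac72+\tfrac32\mu+b\le P^*+\tfrac72+\mu+b.
\]
If $\beta_3$ is exceptional, then $b=0$ and at least two pieces are of the second kind. We get $6.05+\frac12\mu\le5.75+\mu$, which is false for $\mu\le\frac12$.

So $p_3\ge P^*$, and $p_1+p_2\le\frac72+\mu+b$. Since $m_1+m_2\ge1+\mu-b$, the two pairs of lower bounds for $p_1$ and $p_2$ yield
\[
\mu+b\ge0.3125,\qquad\tfrac12\mu+\tfrac32b\ge0.275.
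\]
The second inequality forces $b>0$, so $b=m_3-1$. Adding the two with weights $0.3625$ and $0.425$ gives $b+0.575\mu>0.23$. This contradicts \eqref{eq:two}.
\end{proof}

\section{Proofs of the main theorems}\label{Sec:proofs}

\begin{proof}[Proof of Theorem \ref{Th:lifting}]
Clearly (a) implies (b), and (b) implies (c) by Theorem \ref{Th:small}. The sum of four squares is universal over $\Q$ and over $\Q(\sqrt5)$ \cite{Ma}. The form
\[
R=x^2+y^2+z^2+w^2+xy+xz+xw
\]
is universal over $\Q(\rho)$ by \cite[Thm.~1.2]{KY1}. So (c) implies (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:squares}]
The implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are trivial. The implication (d)$\Rightarrow$(a) follows from the universal forms just listed, since
\[
2R=(x+y+z)^2+(y-z)^2+(x+w)^2+w^2.
\]
Assume (c). Let $\alpha\in\OK^+$, and write $2\alpha=Q(v)$ with a classical $\Z$-form $Q$ of rank $r$. The map $x\mapsto Q(x)\bmod2$ is additive on $\Z^r$. After a change of basis, all coefficients of $Q$ are therefore even, except possibly that of $x_1^2$. If this one is even too, then the $\Z$-form $\frac12Q$ represents $\alpha$. Otherwise $v_1^2\in2\OK$, and so $v_1\in2\OK$ because $2$ is unramified. Then the $\Z$-form $\frac12Q(2x_1,x_2,\dots,x_r)$ represents $\alpha$. Theorem \ref{Th:lifting} now gives (d).
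\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:rank}]
We use the device of representing the determinant, taken from \cite[Sec.~4]{KKK}. Let $Q_0=Q(x_1,\dots,x_{n-1},0)$ have Gram matrix $M$ and determinant $\Delta\in\{1,2\}$. Let $Q^*$ be the classical $\Z$-form with Gram matrix $2M^{-1}$. Completing the square gives
\[
2Q(x,y)=Q^*(Mx+yb)+\delta y^2,
\]
where $b\in\OK^{n-1}$ and $\delta=2\det Q/\Delta\in\OK^+$.

Write $\delta=Q(x,y)$. Then $\delta(2-y^2)=Q^*(Mx+yb)\succeq0$. By Theorem \ref{Th:Smyth}, $1+1$ is the only way to write $2$ as a sum of two totally positive integers. Since $\sqrt2\notin K$, it follows that $y^2\in\{0,1\}$. So $\delta$ is represented by $Q_0$ or by $Q^*$. Consequently, all of $2\OK^+$ is represented by $Q^*\perp Q_0$ or by $Q^*\perp Q^*$, and Theorem \ref{Th:squares} applies.

Finally, let $Q$ be a universal ternary classical form. It represents $1$, so it splits as $\langle1\rangle\perp Q'$. It also represents the nonsquare $2$, so $Q'$ represents $1$ or $2$. As the ideal $2\OK$ is squarefree, the representing vector is primitive and extends to a basis. Hence we may take $Q_0=x_1^2+x_2^2$ or $x_1^2+2x_2^2$. Fields of odd degree admit no universal ternary form \cite[Lemma~3]{EK}, so $K=\Q(\sqrt5)$.
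\end{proof}

\end{document}
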